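\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,latexsym}

\newcommand{\Kt}{\widetilde{K}}
\newcommand{\Ft}{\widetilde{F}}
\newcommand{\Kc}{K^{cyc}}
\newcommand{\Xc}{X^{cyc}}
\newcommand{\q}{\mathbb{Q}}
\newcommand{\zp}{\mathbb{Z}_p}
\newcommand{\G}{\operatorname{Gal}}
\newcommand{\ann}{\operatorname{Ann}}
\newcommand{\g}{\mathcal{G}}
\newcommand{\h}{\mathcal{H}}
\newcommand{\el}{\mathcal{L}}
\newcommand{\oh}{\mathcal{O}}
\newcommand{\la}{\Lambda}
\newcommand{\ep}{\varepsilon}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{con}{Conjecture}

\begin{document}

\title{Greenberg's Conjecture and Logarithms of Units}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11R23; Secondary 11R18, 11J81}

\begin{abstract}
We give a short proof of Marshall's theorem that Greenberg's pseudo-null conjecture holds for every field $\q(\zeta_{p^n})$ when $p$ satisfies Vandiver's conjecture, $\lambda_p=1$, and a condition on units. The proof treats all $n$ at once and does not need the condition on units. It consists of a commutator calculation, Artin reciprocity, and the six exponentials theorem.
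\end{abstract}

\maketitle

\section{Greenberg's conjecture}
Iwasawa theory assembles the class groups in a tower of number fields into one module over a power series ring. Greenberg has predicted that this module is small when the tower is built from all the $\zp$-extensions of its base. We begin by recalling the prediction and what is known about it for cyclotomic fields.

Fix an odd prime $p$. For a number field $F$, write $A(F)$ for the $p$-part of its class group and $\Ft$ for the compositum of its $\zp$-extensions. Then $\Gamma=\G(\Ft/F)$ is isomorphic to $\zp^d$ for some $d$, and $\la=\zp[[\Gamma]]$ is a regular local ring of dimension $d+1$. Let $X$ be the Galois group of the maximal unramified abelian pro-$p$-extension of $\Ft$, a $\la$-module under conjugation.

\begin{con}[\cite{Green}, Conjecture 3.5]
The module $X$ is pseudo-null; that is, $\ann_\la(X)$ lies in no prime ideal of height less than $2$.
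\end{con}

From now on $K=\q(\zeta_p)$, and $\lambda_p$ is the lambda invariant of its cyclotomic $\zp$-extension $\Kc$. Let $\pi$ be the prime of $K$ over $p$, let $U=\oh_{K_\pi}^\times$, and let $\overline{E}\subset U$ be the closure of the global units. The purpose of this note is to give a simple proof of the following result.

\begin{thm}
Assume that
\begin{enumerate}
\item $p$ does not divide the class number of $\q(\zeta_p+\zeta_p^{-1})$ (Vandiver's conjecture), and
\item $\lambda_p=1$.
\end{enumerate}
Then Conjecture~1 is true for $F=\q(\zeta_{p^n})$, for every $n\geq 1$.
\end{thm}

Marshall (\cite{Ma}, Theorem~1) obtained this conclusion under the additional hypothesis
\[v_p(|(U/\overline{E})[p^\infty]|)\leq v_p(|A(K)|),\]
extending work of McCallum~\cite{McCal} on the case $n=1$, $|A(K)|=p$. He treats $K$ first and then climbs the tower by a second theorem. Both steps use duality theory to translate the conjecture into a statement about the $p$-ramified Iwasawa module. Both then rely on McCallum's theorem on the Kummer extension generated by $p$-units, on his lemma on one-relator Galois groups, and on Leopoldt's conjecture for abelian fields, which comes from Baker's theory of linear forms in logarithms.

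A second approach, due to McCallum and Sharifi (\cite{MS}, Corollary~10.5), derives the conjecture for $K$ from the non-vanishing of a cup product of cyclotomic $p$-units. Sharifi~\cite{Sh} settled the case $n=1$, $p<1000$ along these lines. The cup product can be studied by means of modular curves, and it is likely that Marshall's additional hypothesis could also be removed using the deep results of Fukaya and Kato~\cite{FK}. For another way of passing from a field to its $p$-extensions, see Kleine~\cite{Kl}.

We use none of these results. If $X$ is not pseudo-null, then taking commutators with an element of inertia produces a family of cocycles. Differentiating the family gives a linear relation between $p$-adic logarithms of units in the unramified cyclic extension of $K$ of degree $p$, and we show that no such relation exists. Apart from class field theory and the textbook description of the class groups in $\Kc$, which Marshall also uses, the only ingredient is the six exponentials theorem. We include its brief classical proof.

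Several of the ideas have precedents. The inclusion of the $p$-Hilbert class field of $K$ in $\Kt$ is exploited in~\cite{Ma}, there to make ideals capitulate. Testing pseudo-nullity over the Iwasawa algebra of $\G(\Ft/\Kc)$ is standard; see~\cite{HS}, and Section~4 of~\cite{Sh}, which credits a related argument to Greenberg. Differentiating a cocycle at a locally trivial character and then applying reciprocity is modeled on the work of Dasgupta, Darmon and Pollack~\cite{DDP} on the Gross--Stark conjecture. Transcendence has long been used to bound the ranks of $p$-adic regulators; see~\cite{Mak} and its references.

The note is arranged as follows. Section~2 sets up the fields involved and constructs the cocycle. Section~3 derives the relation between logarithms (Theorem~2). Section~4 rules the relation out, which proves Theorem~1.

\section{Auxiliary fields and cocycles}
The hypotheses of Theorem~1 are in force throughout. Let $\Xc$ be the Galois group of the maximal unramified abelian pro-$p$-extension of $\Kc$. Plus and minus parts refer to complex conjugation. The hypotheses enter only through the following well-known facts.

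\begin{lem}
We have $\Xc\simeq\zp$, and $A(K)=A(K)^-$ is cyclic and non-zero. The unique unramified cyclic extension $L/K$ of degree $p$ is contained in $\Kt$.
\end{lem}

\textbf{Proof}: Only $\pi$ ramifies in $\Kc/K$, and it is totally ramified, so $A(K)$ is the group of $\G(\Kc/K)$-coinvariants of $\Xc$ (\cite{Wash}, Proposition~13.22). By Vandiver's conjecture and Nakayama's lemma, $\Xc$ equals its minus part. It is therefore $\zp$-free of rank $\lambda_p=1$ (\cite{Wash}, Theorem~7.15 and Corollary~13.29). The assertions about $A(K)$ follow.

Let $Z$ be the minus part of the Galois group of the maximal abelian pro-$p$-extension of $K$ unramified outside $p$. By class field theory $Z$ has the same $\zp$-rank as the minus part of the principal local units, namely $(p-1)/2$. By Kummer theory $\operatorname{Hom}(Z,\mu_p)$ is an extension of $A(K)^+[p]=0$ by the plus part of $\oh_K[1/p]^\times\otimes\mathbb{F}_p$, so it has dimension $(p-1)/2$ as well. Hence $Z$ is $\zp$-free, and the extension of $K$ with group $Z$ lies in $\Kt$. This extension contains $L$ because $A(K)=A(K)^-$. $\Box$

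\medskip
In particular $p$ is irregular, so $p\geq 7$. Fix $F=\q(\zeta_{p^n})$. Then $F\subset\Kc\subset\Kt\subset\Ft$, and $d\geq 2$. Let $\el$ be the maximal unramified abelian pro-$p$-extension of $\Ft$. Besides $X=\G(\el/\Ft)$ and $\Gamma=\G(\Ft/F)$, we shall need these Galois groups:
\vspace{.1in}

\begin{tabular}{lll}
$\g$ & & the group $\G(\el/F)$ \\
$\h$ & & the subgroup $\G(\el/\Kc)$ \\
$H$ & & the image $\G(\Ft/\Kc)\simeq\zp^{d-1}$ of $\h$ in $\Gamma$ \\
$P$ & & the group $\G(L/K)=\G(LF/F)$, a quotient of $\Gamma$ by Lemma~1
\end{tabular}
\vspace{.1in}

\noindent We put $R=\zp[[H]]$, a domain of dimension $d$. Functions on a quotient of $\g$ will also be regarded as functions on $\g$.

Fix an embedding $\overline{\q}\subset\overline{\q}_p$, and let $I\subset\g$ be the inertia group of the resulting prime. As $I\cap X=1$, the group $I$ embeds in $\Gamma$, and so \textit{$I$ is abelian}. The extension $\el/F$ is unramified outside $p$, and $p$ is totally ramified in $\Kc$. It follows that $\g=\h I$, that $\Gamma/I$ is a quotient of the finite group $A(F)$, and that $\h^{ab}$ modulo the image of $I\cap\h$ is a quotient of $\Xc\simeq\zp$. By the Burnside basis theorem we may therefore fix $x\in\h$ such that
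\begin{equation}\label{gen}
\text{$\h$ is topologically generated by $x$ and $I\cap\h$.}
\end{equation}

\begin{lem}
Suppose $X$ is not pseudo-null. Then there are a continuous character $\kappa:\Gamma\to R^\times$, with $\kappa(h)=h$ for $h\in H$, and a continuous map $\delta:\g\to R$ such that
\[\delta(gg')=\delta(g)+\kappa(g)\delta(g'),\qquad \delta(I)=0,\qquad \delta(x)=1.\]
\end{lem}

\textbf{Proof}: For $t\in I$, define $\delta_t:\g\to X$ by $\delta_t(g)=tgt^{-1}g^{-1}$. Writing $X$ additively, we have
\[\delta_t(gg')=\delta_t(g)+g\,\delta_t(g'),\qquad \delta_t(I)=0,\qquad \delta_t(y)=(t-1)y\quad (y\in X).\]
Let $B_t=R\,\delta_t(x)$. The elements $g\in\h$ with $\delta_t(g)\in B_t$ form a closed subgroup, which is all of $\h$ by \eqref{gen}. Since $\g=\h I$, every value of $\delta_t$ lies in $B_t$. Thus $B_t$ contains $(t-1)X$. It is also a $\la$-submodule, because $g\,\delta_t(x)=\delta_t(gx)-\delta_t(g)$.

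If $\ann_R(B_t)=0$ for some $t$, we identify $B_t$ with $R$ using the basis $\delta_t(x)$. Then $\Gamma$ acts on it through a character $\kappa$, and $\delta=\delta_t$ is as required.

Otherwise, for every $t$ the ring $\la/\ann_\la(B_t)\simeq R/\ann_R(B_t)$ has dimension at most $d-1$, so $B_t$ is pseudo-null. Let $t_1,\dots,t_d$ be topological generators of $I$. The quotient $X/\sum_jB_{t_j}$ is a module over $\zp[\Gamma/I]$, a ring of dimension $1\leq d-1$, so it too is pseudo-null. Then $X$ is pseudo-null, contrary to assumption. $\Box$

\section{A relation between logarithms}
The prime $\pi$ is principal, so it splits completely in $L$, and our embedding places $L$ inside $K_\pi$. By its uniqueness $L$ is Galois over $\q$. The decomposition group $\Delta=\G(K_\pi/\q_p)$ is cyclic of order $p-1$, and
\[G:=\G(L/\q)=P\rtimes\Delta.\]
The element $c\in\Delta$ of order $2$ induces complex conjugation on $K$. By Lemma~1 it acts on $P$ by inversion.

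Using the $p$-adic logarithm, define homomorphisms $\ell,\nu:U\to K_\pi$ by
\[\ell(u)=\log(u/cu),\qquad \nu(u)=\log N_{K_\pi/\q_p}(u).\]
Both vanish on $\overline{E}$. The reciprocity map $U/\overline{E}\to\G(\Kt/K)$ has finite kernel and cokernel, so $\ell$ and $\nu$ come from unique continuous homomorphisms $\G(\Kt/K)\to K_\pi$. We use the same letters for these and for their pullbacks to $\Gamma$. Up to sign $\nu$ is the logarithm of the cyclotomic character, so its kernel in $\Gamma$ is $H$.

\begin{thm}
Suppose $X$ is not pseudo-null. Then there are constants $b_\sigma\in K_\pi$ such that
\begin{equation}\label{rel}
\ell(u)=\sum_{\sigma\in P}b_\sigma\,\nu(\sigma u)\qquad\text{for all } u\in\oh_L^\times.
\end{equation}
\end{thm}

\textbf{Proof}: Take $\kappa$ and $\delta$ from Lemma~2, and let $\chi:P\to K_\pi^\times$ be a non-trivial character. We have $\chi(I)=1$, and hence $\chi(x)\neq 1$, since $I$ and $x$ generate $\g$. The character
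\[h\longmapsto\chi(h)(1+\ell(h)\ep)\]
of $H$ takes its values in a compact subring of $K_\pi[\ep]/(\ep^2)$, so it extends to a continuous ring homomorphism $R\to K_\pi[\ep]/(\ep^2)$. Apply this homomorphism to the values of $\kappa$ and $\delta$, keeping their names, and write
\[\kappa=\kappa_0(1+\kappa_1\ep),\qquad (1-\chi(x))\,\delta=f_0+f_1\ep.\]
Here $\kappa_0$ is a multiplicative character of $\Gamma$ equal to $\chi$ on $H$, and $\kappa_1$ is an additive one equal to $\ell$ on $H$. Since $\Gamma/H\simeq\zp$,
\[\kappa_1=\ell-a_\chi\nu\qquad\text{for some } a_\chi\in K_\pi.\]

Consider first the constant terms. On $\h$, both $f_0$ and $1-\chi$ are cocycles for the character $\chi$, and they agree on the generators \eqref{gen}. Both functions are also invariant under right translation by $I$. Hence $f_0=1-\chi$ on $\g=\h I$. For $i\in I$, the equation $f_0(ix)=\kappa_0(i)f_0(x)$ now gives $\kappa_0(i)=1$. Hence $\kappa_0=\chi$ on $\g$.

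Now consider the coefficients of $\ep$. On the subgroup $\g'=\G(\el/LF)$ we have $\kappa_0=1$ and $f_0=0$, so the cocycle identity makes $f_1$ a homomorphism there. For $g\in\g$ and $i\in I$ the same identity yields
\[\delta(gig^{-1})=(1-\kappa(i))\,\delta(g)=-\ep\,\kappa_1(i)\,\delta(g),\]
and so $f_1(gig^{-1})=(\chi(g)-1)\kappa_1(i)$. Therefore $\psi=f_1+\kappa_1$ is a continuous homomorphism $\g'\to K_\pi$ satisfying
\begin{equation}\label{psi}
\psi(gig^{-1})=\chi(g)\kappa_1(i)\qquad(g\in\g,\ i\in I).
\end{equation}

We apply Artin reciprocity over $LF$ to a unit $u\in\oh_L^\times$. Let $w$ be the prime of $LF$ given by our embedding. The primes over $p$ are the $\sigma w$ with $\sigma\in P$, and they are distinct. Choose $i_\sigma\in I$ whose image in $(\g')^{ab}$ is the local symbol of $\sigma^{-1}u$ at $w$, and choose a lift $g_\sigma\in\g$ of $\sigma$. The local symbol of $u$ at $\sigma w$ is then the image of $g_\sigma i_\sigma g_\sigma^{-1}$. At places not over $p$ the symbol of $u$ is trivial. The product of all the symbols is $1$, so \eqref{psi} gives
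\[\sum_{\sigma\in P}\chi(\sigma)\kappa_1(i_\sigma)=0.\]
By norm compatibility of local symbols, $i_\sigma$ acts on $\Kt$ as the symbol of $(\sigma^{-1}u)^{[F:K]}\in U$. Dividing by $[F:K]$, we obtain
\[\sum_{\sigma\in P}\chi(\sigma)\,\ell(\sigma^{-1}u)=a_\chi\sum_{\sigma\in P}\chi(\sigma)\,\nu(\sigma^{-1}u).\]
This also holds for the trivial character, with $a_\chi=0$, since the left side is then $\ell(N_{L/K}u)=0$. Averaging over all $p$ characters gives \eqref{rel}. $\Box$

\section{Units of the class field}
It remains to see that \eqref{rel}, in which $n$ no longer appears, is impossible. We use the following case of the $p$-adic six exponentials theorem. The complex theorem is due to Lang and Ramachandra; for the $p$-adic version see Serre~\cite{Serre} and Lang~\cite{Lang}. The proof is the standard one, reproduced for completeness.

\begin{thm}[\cite{Serre}, \cite{Lang}]
Let $\alpha_j,\beta_j\in\oh_L^\times$ and $b\in K_\pi$ satisfy $\log\beta_j=b\log\alpha_j$ for $j=1,2,3$. If the $\log\alpha_j$ are linearly independent over $\q$, then $b\in\q$.
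\end{thm}

\textbf{Proof}: Suppose $b\notin\q$. Put $\oh=\oh_{K_\pi}$, and choose a power $q$ of $p$ with $q,qb\in p\oh$. After raising the six units to a common power, we may assume that they lie in $1+p\oh$ and that $z_j=q^{-1}\log\alpha_j$ lies in $p\oh$. Let $S_M\subset p\oh$ be the set of the $M^3$ points $\sum m_jz_j$ with integers $0\leq m_j<M$. For large $N$, put $D=\lceil(2[L:\q]N^3)^{1/2}\rceil$ and consider
\[\Phi(z)=\sum_{0\leq r,s<D}a_{rs}\exp\bigl(q(r+sb)z\bigr),\qquad a_{rs}\in\mathbb{Z}.\]
This lies in the ring $\oh\langle z\rangle$ of power series over $\oh$ whose coefficients tend to $0$. At a point of $S_M$ the exponential takes the value $\prod_j(\alpha_j^r\beta_j^s)^{m_j}\in\oh_L$. The complex absolute values of this number, and its coordinates in a fixed integral basis, are at most $e^{O(DM)}$, with a constant independent of $N$ and $M$.

Vanishing on $S_N$ imposes at most $D^2/2$ integral linear equations on the $D^2$ unknowns $a_{rs}$. By the pigeonhole principle (Siegel's lemma) there is a non-zero solution with $|a_{rs}|\leq e^{O(DN)}$. The numbers $r+sb$ are distinct, so $\Phi\neq0$, and by Strassmann's theorem $\Phi$ has finitely many zeros in $\oh$. Let $M\geq N$ be maximal with $\Phi(S_M)=0$, and take $y\in S_{M+1}$ with $\Phi(y)\neq0$. Since $\prod_{a\in S_M}(z-a)$ divides $\Phi$ in $\oh\langle z\rangle$, we have $\Phi(y)\in p^{M^3}\oh$. So the norm of $\Phi(y)\in\oh_L$ is a non-zero integer divisible by $p^{M^3}$. Its absolute value is at most $e^{O(DM)}\leq e^{O(M^{5/2})}$, which is absurd for large $N$. $\Box$

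\medskip
\textbf{Proof of Theorem 1}: Suppose $X$ is not pseudo-null. Let $V=\oh_L^\times\otimes\q$, written additively. The kernel of $\log$ on $U$ consists of roots of unity, so $\log:V\to K_\pi$ is injective. Let $N_P$ and $N_\Delta$ be the sums in $\q[G]$ of the elements of $P$ and of $\Delta$. Theorem~2 says that
\begin{equation}\label{rel2}
\log\bigl((1-c)u\bigr)=\sum_{\sigma\in P}b_\sigma\log(N_\Delta\sigma u)\qquad\text{for all } u\in V.
\end{equation}
Let $\tau$ generate $P$, and recall that $c\tau=\tau^{-1}c$.

\textit{Case 1: some $\rho\neq1$ in $\Delta$ commutes with $P$.} Then $\rho$ is central in $G$ and $\rho\neq c$. The right side of \eqref{rel2} vanishes for $u\in(1-\rho)V$, so $(1-c)(1-\rho)$ annihilates $V$. The elements of $Pc$ are all conjugate, so $c$ is a complex conjugation of $L$, and Dirichlet's unit theorem gives
\[(V\otimes\mathbb{R})\oplus\mathbb{R}\simeq\mathbb{R}[G/\langle c\rangle].\]
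Thus $(1-c)(1-\rho)$ annihilates this permutation module. But, writing $[g]$ for the coset $g\langle c\rangle$,
\[(1-c)(1-\rho)[\tau]=[\tau]-[\tau\rho]-[\tau^{-1}]+[\tau^{-1}\rho]\neq0,\]
since $[\tau]$ differs from both $[\tau\rho]$ and $[\tau^{-1}]$. This is a contradiction.

\textit{Case 2: $\Delta$ acts faithfully on $P$.} Having order $p-1$, it then permutes the non-trivial elements of $P$ simply transitively. Let $\eta\in V^\Delta$. We have $N_P\eta\in V^G=0$, and therefore
\[N_\Delta\eta=(p-1)\eta,\qquad N_\Delta\sigma\eta=(N_P-1)\eta=-\eta\quad(1\neq\sigma\in P).\]
Taking $u=\tau\eta$ in \eqref{rel2}, we find a constant $b\in K_\pi$ such that
\[\log\bigl((\tau-\tau^{-1})\eta\bigr)=b\log\eta\qquad\text{for all }\eta\in V^\Delta.\]
The fixed field of $\Delta$ has degree $p\geq7$, so it contains three independent units. By Theorem~3, $b$ is rational, and so $\tau-\tau^{-1}-b$ annihilates $V^\Delta\neq0$. However, $V^\Delta$ lies in the kernel of $N_P$. This kernel is a vector space over $\q[P]/(N_P)\simeq\q(\zeta_p)$, on which $\tau-\tau^{-1}-b$ acts as the scalar $\zeta_p-\zeta_p^{-1}-b\neq0$. This is again a contradiction, so $X$ is pseudo-null. $\Box$

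\begin{thebibliography}{99}

\bibitem{DDP} S.~Dasgupta, H.~Darmon and R.~Pollack, \textit{Hilbert modular forms and the Gross--Stark conjecture}, Ann. of Math. \textbf{174} (2011), 439--484.

\bibitem{FK} T.~Fukaya and K.~Kato, \textit{On conjectures of Sharifi}, Kyoto J. Math. \textbf{64} (2024).

\bibitem{Green} R.~Greenberg, \textit{Iwasawa theory---past and present}, Adv. Stud. Pure Math. \textbf{30} (2001), 335--385.

\bibitem{HS} Y.~Hachimori and R.~Sharifi, \textit{On the failure of pseudo-nullity of Iwasawa modules}, J. Algebraic Geom. \textbf{14} (2005), 567--591.

\bibitem{Kl} S.~Kleine, \textit{Relative extensions of number fields and Greenberg's Generalised Conjecture}, Acta Arith. \textbf{174} (2016), 367--392.

\bibitem{Lang} S.~Lang, \textit{Introduction to Transcendental Numbers}, Addison-Wesley, 1966.

\bibitem{Mak} A.~Maksoud, \textit{On the rank of Leopoldt's and Gross's regulator maps}, arXiv:2201.08203.

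\bibitem{Ma} D.~C. Marshall, \textit{Greenberg's conjecture and cyclotomic towers}, arXiv:math/0109229.

\bibitem{McCal} W.~G. McCallum, \textit{Greenberg's conjecture and units in multiple $\zp$-extensions}, Amer. J. Math. \textbf{123} (2001), 909--930.

\bibitem{MS} W.~G. McCallum and R.~T. Sharifi, \textit{A cup product in the Galois cohomology of number fields}, Duke Math. J. \textbf{120} (2003), 269--310.

\bibitem{Serre} J.-P. Serre, \textit{D\'ependance d'exponentielles $p$-adiques}, S\'eminaire Delange--Pisot--Poitou \textbf{7} (1965--1966), no.~2, expos\'e 15.

\bibitem{Sh} R.~T. Sharifi, \textit{On Galois groups of unramified pro-$p$ extensions}, Math. Ann. \textbf{342} (2008), 297--308.

\bibitem{Wash} L.~C. Washington, \textit{Introduction to Cyclotomic Fields}, 2nd ed., Graduate Texts in Mathematics 83, Springer, 1997.

\end{thebibliography}

\end{document}
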